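\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=25mm,right=25mm,top=20mm,bottom=20mm,includefoot,includehead]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\brk}{{\underline{\mathbf{rk}}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\VSPb}{\underline{\mathrm{VSP}}}

\title[A linear gap at minimal border rank]{A linear gap in the minimal border rank Comon's conjecture}
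\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The border Comon's conjecture predicts that a concise symmetric tensor in $(\CC^n)^{\otimes d}$ of border rank $n$ has symmetric border rank $n$. For every $d\geq 3$ and all large $n$ we construct such tensors with symmetric border rank at least $(1+c_d)n$, where $c_d>0$. A gap linear in $n$ is the largest possible. Every partially symmetric border rank of these tensors, other than the fully symmetric one, equals $n$. We also show that the concise symmetric tensors of minimal border rank form a set of dimension $n^2+\Theta(n^{d/(d-1)})$, where the conjecture predicts $n^2$.
\end{abstract}

\maketitle

\section{Introduction}

A symmetric tensor $F\in(\CC^n)^{\otimes d}$ can be approximated by sums of arbitrary rank one tensors, or by sums of $d$-th powers. The least numbers of summands needed are its border rank $\brk(F)$ and its symmetric border rank $\brk_S(F)$. The border Comon's conjecture asserts that they agree.

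For exact decompositions the answer is known to be negative. The method goes back to Shitov \cite{Shi18}; see also the erratum \cite{Dra24}. Lovitz \cite{Lov26} gives a counterexample in $(\CC^{27})^{\otimes 3}$ and surveys the earlier ones. Their lower bounds concern exact rank and say nothing about limits.

A concise tensor has border rank at least $n$, and has \emph{minimal border rank} when equality holds. Ma\'ndziuk and Ventura singled out this case.

\begin{conj}[{\cite[Conjecture 1.1]{MV24}}]\label{conj}
If a concise symmetric tensor $F\in(\CC^n)^{\otimes d}$ satisfies $\brk(F)=n$, then $\brk_S(F)=n$.
\end{conj}

There is a good deal of evidence in its favour. Buczy\'nski, Ginensky and Landsberg \cite{BGL13} proved it for $d\geq 2n-1$, and it holds for $1$-generic tensors of order three \cite[Proposition 5.6.1.6]{Lan17}. Using border apolarity \cite{BB21}, Ma\'ndziuk and Ventura characterized the equality of the two border ranks by the existence of a special ideal in the border variety of sums of powers $\VSPb(F,n)$ \cite[Theorem 5.3]{MV24}. They found such an ideal when $n\leq d+1$, when $F$ is tame, when $F$ is sharp, and when $d=3$ and $n\leq 5$.

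Between the two border ranks lie the partially symmetric ones $\brk_{\dd}(F)$, indexed by the compositions $\dd$ of $d$; see Definition \ref{def:ranks}. Gesmundo, Oneto and Ventura \cite[Question 1.2]{GOV19} asked whether their exact counterparts equal the symmetric rank. Replacing $\brk$ by $\brk_{\dd}$ gives weaker versions of Conjecture \ref{conj}.

\subsection{Results}
We show that the conjecture and all these weaker versions fail by a constant factor.

\begin{theo*}[Theorem \ref{thm:main}]
Let $d\geq 3$. There is $c_d>0$ such that, for every sufficiently large $n$, some concise symmetric tensor $F\in(\CC^n)^{\otimes d}$ satisfies
\[
\brk(F)=\brk_{\dd}(F)=n\ \text{ for all }\dd\neq(d),\qquad\text{and}\qquad \brk_S(F)\geq(1+c_d)\,n .
\]
\end{theo*}

One always has $\brk_S(F)\leq 2^{d-1}\brk(F)$. So for fixed $d$ the largest value of $\brk_S(F)-\brk(F)$ at minimal border rank is $\Theta(n)$. We do not determine the best constant: our $c_d$ is very small, and $n$ has to be very large.

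The same construction measures how many counterexamples there are. The forms of symmetric border rank at most $n$ in $n$ variables make up a cone of dimension $n^2$.

\begin{theo*}[Theorem \ref{thm:dim}]
For fixed $d\geq3$, the set of concise symmetric tensors of minimal border rank in $(\CC^n)^{\otimes d}$ has dimension $n^2+\Theta(n^{d/(d-1)})$.
\end{theo*}

\noindent{\bf Outline of the proof of Theorem \ref{thm:main}.}
Suppose that a form $F$ contains terms $\sum_\sigma x_\sigma q_\sigma$, and that the variables $x_\sigma$ occur nowhere else. Let $\Psi=\sum_\sigma\varepsilon_\sigma\otimes q_\sigma$ be a symmetric tensor, with $\varepsilon_\sigma$ linear. In the $j$-th tensor factor, substitute $x_\sigma+(\mu_j/\tau)\varepsilon_\sigma$ for $x_\sigma$. If $\sum_j\mu_j=0$, this does not change $F$. If we first deform the slice $q_\sigma$ of the $j$-th factor to $q_\sigma+(\tau/\mu_j)b_\sigma^{d-1}$, the same substitution adds the symmetric tensor $\sum_\sigma\varepsilon_\sigma b_\sigma^{d-1}$, which survives as $\tau\to0$. Thus each $\Psi$ provides a parameter, and the condition $\sum_j\mu_j=0$ is where the factors are treated differently.

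In a dimension count we gain one for each independent $\Psi$ and lose one for each linear syzygy of the $q_\sigma$. For the basis polynomials of subspaces of $\FF_2^r$, the gain has order $n^{d/(d-1)}$ and the loss is $O(n)$. We place these polynomials, with the required deformation, in a tensor of minimal border rank glued from pieces of bounded size. Finally we restrict to $m=O(n^{1/(d-1)})$ variables. There each $d$-th power accounts for only $m$ parameters, so linearly many extra powers are needed.

Several ingredients have precedents. Modifying a tensor by multiples of adjoined slices is central to \cite{Shi18}. The limit in Lemma \ref{lem:limit} is the one behind the wild forms of \cite{BB15,HMV20}. Lemma \ref{lem:translates} is the stationarity argument of {\AA}dlandsvik \cite{Adl88} and Nenashev \cite{Nen17}, in the form given by Taveira Blomenhofer and Casarotti \cite{TBC23}. Lemma \ref{lem:frame} is a finite field analogue of Gleason's theorem on frame functions \cite{Gle57}. The upper bound in Theorem \ref{thm:dim} uses the centroid, or $111$-algebra, studied in \cite{JLP24}.

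\medskip
\noindent{\bf Organization of the paper.}
In \S\ref{sec:prelim} we fix conventions and prove two general lemmas. In \S\ref{sec:completion} we build the pieces to be glued, and in \S\ref{sec:basis} we study basis polynomials. In \S\ref{sec:family} we define our tensors and bound their partially symmetric border ranks from above. In \S\ref{sec:lower} we bound their symmetric border rank from below and prove the two theorems.

\section{Preliminaries}\label{sec:prelim}

Fix $d\geq3$. We regard a tensor as a $d$-linear function on a complex vector space $V$. A form $F$ of degree $d$ is identified with the symmetric tensor satisfying $F(v,\ldots,v)=F(v)$. Its derivative along $v$ is $\partial_vF=d\,F(v,\cdot,\ldots,\cdot)$, and we put $\partial F=\{\partial_vF\mid v\in V\}$. The form is \emph{concise} if $\dim\partial F=\dim V$.

\begin{definition}[{\bf Border ranks}]\label{def:ranks}
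Let $\dd=(d_1,\ldots,d_k)$ be a sequence of positive integers with sum $d$. It divides the tensor factors into $k$ consecutive groups. We write $\brk_{\dd}(F)$ for the least $N$ such that $F$ is a limit of sums of $N$ tensors $\ell_1^{\otimes d_1}\otimes\cdots\otimes\ell_k^{\otimes d_k}$ with $\ell_i\in V^*$. In particular $\brk=\brk_{(1,\ldots,1)}$ and $\brk_S=\brk_{(d)}$.
\end{definition}

A concise form satisfies
\begin{equation}\label{eq:chain}
\dim V\leq\brk(F)\leq\brk_{\dd}(F)\leq\brk_S(F)\leq2^{d-1}\brk(F).
\end{equation}
The first inequality is the flattening bound. The last follows by symmetrizing, since a product of $d$ linear forms is a sum of $2^{d-1}$ powers.

\begin{definition}[{\bf Diagonal algebras}]
A \emph{diagonal algebra} is $A=\CC^N$, with coordinatewise multiplication, together with a functional $\tr(a)=\sum_i\lambda_ia_i$ in which all $\lambda_i\neq0$. Orthogonal complements in $A$ refer to the nondegenerate pairing $\tr(ab)$.
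\end{definition}

Direct sums and tensor products of diagonal algebras are diagonal algebras. A product of subspaces of an algebra always means the span of the products of their elements.

\begin{lemma}\label{lem:limit}
Let $A$ be a diagonal algebra and let $f_j,g_j\colon V\to A$ be linear maps, for $1\leq j\leq d$. Assume that $\tr(f_1(v_1)\cdots f_d(v_d))=0$ identically, and that $(f_j,g_j)$ depends only on the group of $\dd$ containing $j$. Then the tensor
\[
(v_1,\ldots,v_d)\longmapsto\sum_{j=1}^d\tr\Big(g_j(v_j)\prod_{l\neq j}f_l(v_l)\Big)
\]
has $\brk_{\dd}$ at most $\dim A$.
\end{lemma}
\begin{proof}
It is the limit of $t^{-1}\tr\prod_j\big(f_j(v_j)+t\,g_j(v_j)\big)$ as $t\to0$. Each coordinate of $A$ contributes one summand of the required type.
\end{proof}

We include a proof of the next known result in the form we need.

\begin{lemma}[\cite{Adl88,Nen17,TBC23}]\label{lem:translates}
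Let $M$ be an irreducible $\GL_m$-module and $T\subseteq M$ a subspace of dimension $e$. If $(n+e)e\leq\dim M$, then the sum of $n$ general translates of $T$ is direct.
\end{lemma}
\begin{proof}
Let $T_0,T_1,\ldots$ be general translates and put $a_j=\dim\big(T_0\cap(T_1+\cdots+T_j)\big)$. This sequence is nondecreasing and bounded by $e$.

Suppose that $a_j=a_{j+1}>0$. Then the intersection is unchanged when one of $T_1,\ldots,T_j$ is replaced by a new general translate, hence also when all of them are. So there is a fixed $v\neq0$ lying in $g_1T+\cdots+g_jT$ for general $g_1,\ldots,g_j$. Replacing $g_i$ by $g^{-1}g_i$, we see that this sum contains $gv$ for general $g$. By irreducibility it equals $M$, so $\dim M\leq je$.

If the sum of $n$ general translates is not direct, then $a_{n-1}>0$. Hence $a_j=a_{j+1}>0$ for some $j<n+e$, which contradicts the hypothesis.
\end{proof}

\begin{corollary}\label{cor:blocks}
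Let $n,n_0\geq1$ and let $L_1$ be a vector space of dimension $m_1\geq 2\,d!\,n_0^{2d-2}\,n^{1/(d-1)}$. Let $U_1,\ldots,U_n\subseteq L_1$ be general subspaces of dimension $n_0$. Then the sum of the spaces $S^{d-1}U_i$ is direct, and every subspace $D$ of this sum satisfies
\[
\dim(L_1\cdot D)\geq m_1\dim D-n_0^d\,n .
\]
\end{corollary}
\begin{proof}
The spaces $L_1\cdot S^{d-1}U_i\subseteq S^dL_1$ are general translates of one space, of dimension $e\leq m_1n_0^{d-1}$. Put $C=2\,d!\,n_0^{2d-2}$. Since $d\geq3$, both $n$ and $m_1$ are at most $m_1^{d-1}/C$. Hence $(n+e)e\leq m_1^d/d!\leq\dim S^dL_1$, and the sum of these spaces is direct by Lemma \ref{lem:translates}. So the sum of the $S^{d-1}U_i$ is direct as well. The kernel of $L_1\otimes S^{d-1}U_i\to S^dL_1$ lies in $U_i\otimes S^{d-1}U_i$, which has dimension at most $n_0^d$. Thus the kernel of $L_1\otimes D\to S^dL_1$ has dimension at most $n_0^dn$.
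\end{proof}

\subsection{Notation}
All constants implied by $O$ and $\Theta$ depend only on $d$. For a linear map $\varphi$ and a form $F$ we write $\varphi^*F=F\circ\varphi$.

\section{The completion of a form}\label{sec:completion}

Every form is the restriction of $\tr(a^d)$ to a subspace of a diagonal algebra. We need such a presentation with an additional duality property.

\begin{definition}[{\bf Completions}]\label{def:completion}
Let $T$ be a form of degree $d$ on a nonzero vector space $E$. A \emph{completion} of $T$ consists of a diagonal algebra $A$, an embedding $E\subseteq A$, and a subspace $R\subseteq A$ with $E\cap R=0$, such that
\begin{enumerate}
\item[(i)] $\tr\big((z+\rho)^d\big)=T(z)$ for all $z\in E$ and $\rho\in R$;
\item[(ii)] $(R^{d-1})^\perp=E\oplus R$;
\item[(iii)] $R$ contains an invertible element of $A$.
\end{enumerate}
\end{definition}

By polarization, (i) says that $\tr\prod_j(z_j+\rho_j)=T(z_1,\ldots,z_d)$. In particular, (i) implies the inclusion $\supseteq$ in (ii).

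Let $B_k$ be the diagonal algebra of functions on $\{0,1\}^k\setminus\{0\}$, with
\[
\tr(f)=\sum_{x\neq0}(-1)^{1+x_1+\cdots+x_k}f(x).
\]
The monomials $x^S=\prod_{i\in S}x_i$, for $\emptyset\neq S\subseteq\{1,\ldots,k\}$, form a basis, and $x^Sx^{S'}=x^{S\cup S'}$. For $i\geq1$ let $J_i$ be the span of the $x^S$ with $1\leq|S|\leq i$. Then
\[
J_iJ_j=J_{i+j},\qquad\tr(J_{k-1})=0,\qquad\tr(1)=1 .
\]
In particular $1\notin J_{k-1}$. The element $x_1+\cdots+x_k\in J_1$ is invertible.

\begin{lemma}\label{lem:cube}
Let $A_1$ be a diagonal algebra.
\begin{enumerate}
\item[(a)] The form $\tr(a^d)$ on $A_1$ has a completion.
\item[(b)] If $\dim A_1\geq3$ and $\tr(1)=0$ in $A_1$, then the restriction of this form to $H=\ker\tr$ has a completion.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $k=d+1$, $A=A_1\otimes B_k$, $E=A_1\otimes1$ and $R=A_1\otimes J_1$. Condition (i) holds because $\tr(J_d)=0$. The space $R^{d-1}=A_1\otimes J_{k-2}$ has codimension $(k+1)\dim A_1=\dim(E\oplus R)$, which gives (ii). Condition (iii) is clear.

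(b) Note that $1\in H$. Take
\[
k=3d-3,\qquad A=A_1\otimes B_k,\qquad E=H\otimes1,\qquad R=H\otimes J_1+1\otimes J_3 .
\]
Then $E\cap R=0$ and (iii) holds. Consider a product of $d$ elements, each from $H\otimes1$, $H\otimes J_1$ or $1\otimes J_3$, and not all from $H\otimes 1$. If at least $d-1$ of them come from $1\otimes J_3$, the product lies in $H\otimes B_k$. Otherwise it lies in $A_1\otimes J_{2+3(d-2)}=A_1\otimes J_{k-1}$. In both cases its trace is zero, which proves (i).

For distinct indices $i,j,l$, the space $H$ contains vectors with supports $\{i,j\}$ and $\{i,l\}$. Hence $H^2=A_1$. Taking two, one or no factors from $H\otimes J_1$, and the others from $1\otimes J_3$, we get
\[
R^{d-1}\supseteq A_1\otimes J_{k-4}+H\otimes J_{k-2}+1\otimes J_k .
\]
The right-hand side has codimension $\binom k3+\binom k2+(k+1)\dim H=\dim(E\oplus R)$. This proves (ii).
\end{proof}

\begin{proposition}\label{prop:completion}
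Every form of degree $d$ has a completion.
\end{proposition}
\begin{proof}
Write the form as $\sum_i\lambda_i\ell_i^d$ with all $\lambda_i\neq0$. After adding cancelling pairs, the $\ell_i$ span the dual space. The form is then the restriction of $\tr(a^d)$ to a subspace of a diagonal algebra. We use induction on the codimension of this subspace, starting from Lemma \ref{lem:cube}(a). All the completions constructed will have dimension at least $3$. So let $(A_1,R_1)$ be a completion of a form $T$ on $E$, and let $E'\subset E$ be a hyperplane. We must complete $T|_{E'}$.

Fix a functional on $E\oplus R_1$ with kernel $E'\oplus R_1$. The elements $h\in A_1$ for which $\tr(h\,\cdot)$ extends it form a coset of $(E\oplus R_1)^\perp=R_1^{d-1}$. By (iii), this coset contains an invertible element, which we write as $g^{d-1}$.

We may assume that $\tr(g^d)=0$. If not, add to $A_1$ the summand $\CC^2$ with trace $(s_1,s_2)\mapsto s_1-s_2$, and add $\CC(1,1)$ to $R_1$. The result is again a completion of $T$. Extend $g$ by $(s,\zeta s)$, where $\zeta^{d-1}=1$ and $\zeta\neq1$. The functional $\tr(g^{d-1}\,\cdot)$ vanishes on $(1,1)$, while $\tr(g^d)$ increases by $(1-\zeta)s^d$. A suitable $s\neq0$ makes it zero.

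Now replace $E$, $R_1$ and $\tr$ by $g^{-1}E$, $g^{-1}R_1$ and $\tr(g^d\,\cdot)$. We obtain a completion of $T$ in which $\tr(1)=0$, and in which $H=\ker\tr$ satisfies
\[
H\cap(E\oplus R_1)=E'\oplus R_1 .
\]
Let $(A,R_2)$ be the completion from Lemma \ref{lem:cube}(b), so that $E'\oplus R_1\subseteq H\subseteq A$. Put $R=R_1\oplus R_2$. Conditions (i) and (iii) for $T|_{E'}$ are immediate. An element of $(R^{d-1})^\perp$ is orthogonal to $R_2^{d-1}$, so it equals $z+\rho$ with $z\in H$ and $\rho\in R_2$. By (i) for $(A,R_2)$, its orthogonality to products of $d-1$ elements of $R_1$ means that $z\in(R_1^{d-1})^\perp$ in $A_1$. Hence $z\in H\cap(E\oplus R_1)=E'\oplus R_1$, and (ii) follows.
\end{proof}

\section{Basis polynomials}\label{sec:basis}

Let $r\geq d$. Take one variable $p_v$ for each nonzero $v\in\FF_2^r$, and put $p_0=0$. Let $\Sigma$ and $\Lambda$ be the sets of subspaces of $\FF_2^r$ of dimension $d-1$ and $d$, respectively. Then
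\begin{equation}\label{eq:counts}
|\Sigma|=\Theta(2^{(d-1)r}),\qquad|\Lambda|=\Theta(2^{dr}).
\end{equation}

\begin{definition}[{\bf Basis polynomials}]
For a subspace $\sigma\subseteq\FF_2^r$ of dimension $j$, let $q_\sigma=\sum p_{v_1}\cdots p_{v_j}$, where the sum runs over the unordered bases $\{v_1,\ldots,v_j\}$ of $\sigma$. We regard it as a polynomial with complex coefficients.
\end{definition}

Distinct basis polynomials have no monomial in common, so they are linearly independent. For $c\in\CC^\Lambda$ and $\sigma\in\Sigma$ put
\[
\Psi_c=\sum_{\lambda\in\Lambda}c_\lambda q_\lambda,\qquad\varepsilon_{c,\sigma}=\sum_{v\notin\sigma}c_{\sigma+\langle v\rangle}\,p_v .
\]
Removing $v$ from a basis of $\lambda$ leaves a basis of a complement of $\langle v\rangle$ in $\lambda$. Therefore
\begin{equation}\label{eq:gradient}
\partial_w\Psi_c=\sum_{\sigma\in\Sigma}\varepsilon_{c,\sigma}(w)\,q_\sigma\qquad\text{for every vector }w.
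\end{equation}
So many forms have all their derivatives in the span of the $q_\sigma$. Nevertheless the $q_\sigma$ have few linear syzygies.

\begin{lemma}\label{lem:frame}
The products $p_vq_\sigma$, with $\sigma\in\Sigma$ and $v\notin\sigma$, are linearly independent over $\CC$.
\end{lemma}
\begin{proof}
The monomials of $p_vq_\sigma$ correspond to bases of $\sigma+\langle v\rangle$. So it suffices to treat the pairs with a fixed sum $\lambda\in\Lambda$. These correspond to the pairs $(v,\phi)\in\lambda\times\lambda^*$ with $\phi(v)=1$, by $\sigma=\ker\phi$. Let $f(v,\phi)\in\CC$ be the coefficients of a linear relation. For each basis $v_1,\ldots,v_d$ of $\lambda$, with dual basis $\phi_1,\ldots,\phi_d$, the coefficient of $p_{v_1}\cdots p_{v_d}$ gives
\begin{equation}\label{eq:frame}
f(v_1,\phi_1)+\cdots+f(v_d,\phi_d)=0 .
\end{equation}
Replacing $v_1$ by $v_1+v_2$ changes the dual basis only by replacing $\phi_2$ by $\phi_1+\phi_2$. Hence
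\[
f(v_1+v_2,\phi_1)-f(v_1,\phi_1)=f(v_2,\phi_2)-f(v_2,\phi_1+\phi_2).
\]
The right-hand side is unchanged when $v_1$ is replaced by $v_1+v_3$.

Fix $\phi\neq0$, and put $\Delta_w(v)=f(v+w,\phi)-f(v,\phi)$ for $0\neq w\in\ker\phi$ and $\phi(v)=1$. We have shown that $\Delta_w(v+w')=\Delta_w(v)$ whenever $w'\in\ker\phi$ is independent of $w$. Such a $w'$ exists, since $d\geq3$. Using $w'$ and then $w'+w$, we get $\Delta_w(v+w)=\Delta_w(v)$. But $\Delta_w(v+w)=-\Delta_w(v)$, because $2w=0$. So $\Delta_w=0$, and $f(v,\phi)$ depends only on $\phi$.

Condition \eqref{eq:frame} is symmetric in $\lambda$ and $\lambda^*$, so $f(v,\phi)$ also depends only on $v$. For any nonzero $v,v'\in\lambda$ there is $\phi$ with $\phi(v)=\phi(v')=1$. Thus $f$ is constant, and it is zero by \eqref{eq:frame}.
\end{proof}

\section{A family of tensors of minimal border rank}\label{sec:family}

Let $I=\{(\sigma,v)\mid\sigma\in\Sigma,\ v\in\sigma\}$, where $v=0$ is allowed. For $\sigma\in\Sigma$, let $E_\sigma$ be the vector space with coordinates $u_\iota,a_\iota,b_\iota,a'_\iota,b'_\iota$, where $\iota=(\sigma,v)$ and $v\in\sigma$. Put
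\[
\theta(u,a,b)=a^{d-1}b+u\,b^{d-1},
\]
and define a form on $E_\sigma$ by
\[
T_\sigma=u_{\sigma,0}\;q_\sigma\big((u_{\sigma,v})_{v\neq0}\big)+\sum_{\iota=(\sigma,v),\ v\in\sigma}\big(\theta(u_\iota,a_\iota,b_\iota)-\theta(u_\iota,a'_\iota,b'_\iota)\big).
\]
Up to the names of the variables, $T_\sigma$ depends only on $d$. By Proposition \ref{prop:completion}, the $T_\sigma$ have completions $(A_\sigma,R_\sigma)$ of a common dimension $n_0$, which depends only on $d$. Choose complements $X_\sigma$, so that $A_\sigma=E_\sigma\oplus R_\sigma\oplus X_\sigma$. Taking direct sums over $\sigma\in\Sigma$ gives
\[
A=E\oplus R\oplus X,\qquad N:=\dim A=n_0|\Sigma| ,
\]
and $(A,R)$ is a completion of $T=\sum_\sigma T_\sigma$.

We now glue the pieces. Choose a permutation $\pi$ of $I$ that fixes every $(\sigma,0)$ and, for each $v\neq0$, permutes the pairs with second entry $v$ in a single cycle. Let $Z\subseteq E$ be the subspace, with coordinates $p_v,a_\iota,b_\iota$, given by
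\[
u_{\sigma,v}=p_v,\qquad a'_{\pi\iota}=a_\iota,\qquad b'_{\pi\iota}=b_\iota .
\]
In particular $u_{\sigma,0}=0$ and $u_{\pi\iota}=u_\iota$ on $Z$. The form $T$ vanishes on $Z$, as one sees by writing
\begin{equation}\label{eq:T}
T=\sum_{\sigma}u_{\sigma,0}\,q_\sigma+\sum_{\iota\in I}\big(\theta(u_\iota,a_\iota,b_\iota)-\theta(u_{\pi\iota},a'_{\pi\iota},b'_{\pi\iota})\big).
\end{equation}
Let $Z'$ be a complement of $Z$ in the subspace of $E$ where all $u_{\sigma,0}$ vanish. Let $e_\sigma\in E$ be the basis vector dual to $u_{\sigma,0}$, and let $Z''$ be the span of the $e_\sigma$. Then
\[
A=W\oplus Y,\qquad\text{where}\quad W=Z\oplus R\quad\text{and}\quad Y=Z'\oplus Z''\oplus X .
\]
Functions on a summand are extended to the whole space by projection. In this way $p_v,a_\iota,b_\iota$ are regarded from now on as functions on $A$, through $Z$.

\begin{definition}[{\bf The tensors} $F_c$]
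Let $n\geq N$ and $V=A\oplus\CC^{n-N}$, with coordinates $s_i$ on the second summand. For $c\in\CC^\Lambda$ define forms on $V$ by
\[
G_c=\sum_{\sigma\in\Sigma}\varepsilon_{c,\sigma}\,b_{\sigma,0}^{d-1},\qquad F_c=d\,\tr(y\,w^{d-1})+G_c+\sum_{i=1}^{n-N}s_i^d ,
\]
where $w\in W$ and $y\in Y$ are the components of the argument.
\end{definition}

The linear map $c\mapsto G_c$ is injective, because every $c_\lambda$ occurs as a coefficient of $G_c$.

\begin{proposition}\label{prop:upper}
For all $c\in\CC^\Lambda$ and all $\dd\neq(d)$ we have $\brk_{\dd}(F_c)\leq n$.
\end{proposition}
\begin{proof}
Each $s_i^d$ costs one summand, so we may assume that $n=N$. Since $\dd$ has at least two groups, there are nonzero numbers $\mu_1,\ldots,\mu_d$, constant on each group, with $\sum_j\mu_j=0$. For small $\tau\neq0$ put
\[
B=\prod_{j=1}^d(1-\tau/\mu_j)^{1/(d-1)},\qquad\beta_j=\frac{B}{1-\tau/\mu_j},\qquad\alpha_j=B^{-1/(d-1)}\beta_j ,
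\]
taking the roots close to $1$. Then $\prod_j\beta_j=B$, and therefore
\begin{equation}\label{eq:twist}
\beta_j\prod_{l\neq j}\alpha_l=1,\qquad1-\prod_{l\neq j}\beta_l=\frac{\tau}{\mu_j}\qquad\text{for all }j.
\end{equation}

Let $f_j\colon W\to E\oplus R\subseteq A$ be the inclusion, followed by the map that multiplies each coordinate $a'_{\sigma,0}$ of $E$ by $\alpha_j$ and each $b'_{\sigma,0}$ by $\beta_j$. Let $w_1,\ldots,w_d\in W$. By Definition \ref{def:completion}(i), we can compute $\tr\prod_jf_j(w_j)$ by polarizing \eqref{eq:T}. The terms containing some $u_{\sigma,0}$ vanish. The differences indexed by $(\sigma,v)$ with $v\neq0$ vanish, since the scaling does not affect them. The remaining terms $a_{\sigma,0}^{d-1}b_{\sigma,0}-(a'_{\sigma,0})^{d-1}b'_{\sigma,0}$ vanish by the first equation in \eqref{eq:twist}. Hence $\tr\prod_jf_j(w_j)=0$.

The derivative of $T$ along $e_\sigma$ is $q_\sigma+b_{\sigma,0}^{d-1}-(b'_{\sigma,0})^{d-1}$. So the second equation in \eqref{eq:twist} gives
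\begin{equation}\label{eq:slice}
\tr\Big(e_\sigma\prod_{l\neq j}f_l(w_l)\Big)=\frac1d\Big(q_\sigma\big((w_l)_{l\neq j}\big)+\frac{\tau}{\mu_j}\prod_{l\neq j}b_{\sigma,0}(w_l)\Big).
\end{equation}

Extend $f_j$ by zero on $Y$, and put
\[
g_j(w+y)=y+\frac{\mu_j}{\tau}\sum_\sigma\varepsilon_{c,\sigma}(w)\,e_\sigma .
\]
Lemma \ref{lem:limit} now provides a tensor with $\brk_{\dd}\leq N$. By \eqref{eq:slice} and \eqref{eq:gradient}, its value at $(w_1+y_1,\ldots,w_d+y_d)$ is
\[
\sum_j\tr\Big(y_j\prod_{l\neq j}f_l(w_l)\Big)+\frac{\sum_j\mu_j}{\tau}\,\Psi_c(w_1,\ldots,w_d)+\frac1d\sum_j\sum_\sigma\varepsilon_{c,\sigma}(w_j)\prod_{l\neq j}b_{\sigma,0}(w_l).
\]
The middle term is zero, and the last term is $G_c(w_1,\ldots,w_d)$. As $\tau\to0$, each $f_j$ tends to the inclusion on $W$, so the first term tends to the polarization of $d\,\tr(y\,w^{d-1})$. The limit is $F_c$.
\end{proof}

\section{A bound in the other direction}\label{sec:lower}

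We first degenerate the space of derivatives of $F_0$ to a simpler one. For each $\sigma\in\Sigma$, the coordinates of $R_\sigma\oplus X_\sigma$ together with the $a_{\sigma,v}$ and $b_{\sigma,v}$, for $v\in\sigma$, will be called a \emph{block}. Each variable $s_i$ is a block by itself. The blocks are disjoint, there are at most $n$ of them, and each has at most $n_0$ variables.

Let $\mathcal B$ be the space spanned by the monomials of degree $d-1$ whose variables all lie in one block. Let $Q$ be the span of the $q_\sigma$, for $\sigma\in\Sigma$, in the variables $p_v$. For $\tau\neq0$, let $\delta_\tau\in\GL(V)$ multiply the coordinates $p_v$ by $\tau^2$, multiply $a_\iota$, $b_\iota$ and the coordinates of $Z'\oplus Z''$ by $\tau$, and fix all other coordinates.

\begin{lemma}\label{lem:initial}
The form $F_0$ is concise. As $\tau\to0$, the space $\delta_\tau^*(\partial F_0)$ tends to $Q\oplus D$, where $D\subseteq\mathcal B$ has dimension $n-|\Sigma|$, and no monomial $b_{\sigma,0}^{d-1}$ occurs in an element of $D$.
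\end{lemma}
\begin{proof}
We differentiate along each summand of $V=X\oplus W\oplus Z'\oplus Z''\oplus\CC^{n-N}$. Write $\rho\in R$ and $x\in X$ for the components of the argument.

For $x_0\in X$, the form $\delta_\tau^*\partial_{x_0}F_0$ tends to $d\,\tr(x_0\rho^{d-1})$. By Definition \ref{def:completion}(ii), this is nonzero if $x_0\neq0$.

For $w_0\in W$, the form $\delta_\tau^*\partial_{w_0}F_0$ tends to $d(d-1)\tr(w_0\,x\,\rho^{d-2})$. Suppose that this vanishes identically, and take $\rho\in R$ invertible. Then $w_0\rho^{d-2}$ is orthogonal to $X$. It is also orthogonal to $E\oplus R$, by Definition \ref{def:completion}(i) and because $d\geq3$. Hence $w_0=0$.

Let $z\in Z'$ have coordinates $\dot u_\iota,\dot a_\iota,\dot b_\iota,\dot a'_\iota,\dot b'_\iota$ in $E$. Then $\partial_zF_0=(\partial_zT)|_Z$. By \eqref{eq:T}, the form $\tau^{1-d}\delta_\tau^*\partial_zF_0$ tends to
\[
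\sum_{\iota\in I}\Big((\dot u_\iota-\dot u_{\pi\iota})\,b_\iota^{d-1}+(d-1)(\dot a_\iota-\dot a'_{\pi\iota})\,a_\iota^{d-2}b_\iota+(\dot b_\iota-\dot b'_{\pi\iota})\,a_\iota^{d-1}\Big).
\]
The monomials here are distinct. If the sum vanishes, then $\dot a'_{\pi\iota}=\dot a_\iota$, $\dot b'_{\pi\iota}=\dot b_\iota$, and $\dot u$ is constant on the cycles of $\pi$. Since also $\dot u_{\sigma,0}=0$, we get $z\in Z\cap Z'=0$. The monomial $b_{\sigma,0}^{d-1}$ does not occur, because $\pi$ fixes $(\sigma,0)$.

Finally, $\partial_{e_\sigma}F_0=q_\sigma$, which $\delta_\tau^*$ only rescales, and $\partial F_0/\partial s_i=d\,s_i^{d-1}$.

Each of the five summands is thus mapped injectively to a space of limits, and these five spaces involve disjoint sets of monomials. So their sum has dimension $n$. It follows that $F_0$ is concise and that this sum is the limit of $\delta_\tau^*(\partial F_0)$. The summand $Z''$ gives $Q$. The other four give subspaces of $\mathcal B$, since the product and the trace of $A$ are computed separately in each $A_\sigma$.
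\end{proof}

Put $m_0=2^r-1$. Let $m_1\geq2\,d!\,n_0^{2d-2}\,n^{1/(d-1)}$ be an integer and let $m=m_0+m_1$.

\begin{proposition}\label{prop:count}
The image of the morphism
\[
\Phi\colon\mathrm{Hom}(\CC^m,V)\times\CC^\Lambda\longrightarrow S^d(\CC^m)^*,\qquad(\varphi,c)\longmapsto\varphi^*F_c,
\]
has dimension at least $mn+|\Lambda|-(n_0^d+1)\,n$.
\end{proposition}
\begin{proof}
Put $L=(\CC^m)^*$ and $\mathcal G=\{G_c\mid c\in\CC^\Lambda\}$. The differential of $\Phi$ at $(\varphi,0)$ has image $L\cdot\varphi^*(\partial F_0)+\varphi^*\mathcal G$. Replace $\varphi$ by $\delta_\tau\varphi$ and note that $\delta_\tau^*\mathcal G=\mathcal G$. By Lemma \ref{lem:initial} and the semicontinuity of rank, for every $\varphi$ the image of $\Phi$ has dimension at least
\begin{equation}\label{eq:rank}
\dim\big(L\cdot\varphi^*Q+L\cdot\varphi^*D+\varphi^*\mathcal G\big).
\end{equation}

Write $L=L_0\oplus L_1$ with $\dim L_i=m_i$, and take $U_1,\ldots,U_n\subseteq L_1$ as in Corollary \ref{cor:blocks}. Choose $\varphi$ so that $\varphi^*$ sends the $p_v$ to a basis of $L_0$, the variables of the $i$-th block to independent elements of $U_i$, and the remaining coordinates to zero. Then $\varphi^*$ is injective on $Q$ and on $\mathcal B$, and we omit it from the notation. The space in \eqref{eq:rank} is graded by the degree in $L_0$. It has four pieces, in the distinct degrees $0$, $1$, $d-1$ and $d$.
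\begin{itemize}
\item In degree $0$ it is $L_1\cdot D$. By Corollary \ref{cor:blocks}, this has dimension at least $m_1\dim D-n_0^dn$.
\item In degree $1$ it is $(L_0\otimes D)+\mathcal G\subseteq L_0\otimes\mathcal B$. We have $\mathcal G\subseteq L_0\otimes\langle b_{\sigma,0}^{d-1}\mid\sigma\in\Sigma\rangle$, so the sum is direct by Lemma \ref{lem:initial}. Its dimension is $m_0\dim D+|\Lambda|$.
\item In degree $d-1$ it is $L_1\otimes Q$, of dimension $m_1|\Sigma|$.
\item In degree $d$ it is $L_0\cdot Q$. By Lemma \ref{lem:frame}, this has dimension at least $(m_0-2^{d-1})|\Sigma|$, which is at least $m_0|\Sigma|-n$ because $2^{d-1}\leq n_0$.
\end{itemize}
Adding these and using $\dim D+|\Sigma|=n$ gives the claim.
\end{proof}

\begin{theorem}\label{thm:main}
Let $d\geq 3$. There is $c_d>0$ such that, for every sufficiently large $n$, some concise symmetric tensor $F\in(\CC^n)^{\otimes d}$ satisfies
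\[
\brk(F)=\brk_{\dd}(F)=n\ \text{ for all }\dd\neq(d),\qquad\text{and}\qquad \brk_S(F)\geq(1+c_d)\,n .
\]
\end{theorem}
\begin{proof}
Given a large $n$, take the largest $r$ with $n_0|\Sigma|\leq n$, and the smallest permitted $m_1$. By \eqref{eq:counts} we have $2^r=\Theta(n^{1/(d-1)})$, so
\[
|\Lambda|=\Theta(n^{d/(d-1)}),\qquad m=\Theta(n^{1/(d-1)}).
\]
Let $F=F_c$ for a general $c\in\CC^\Lambda$. It is concise, because $F_0$ is and conciseness is an open condition. By Proposition \ref{prop:upper} and \eqref{eq:chain}, $\brk(F)=\brk_{\dd}(F)=n$ for all $\dd\neq(d)$.

Let $k=\brk_S(F)$. The condition $\brk_S\leq k$ is closed and is preserved by linear substitutions, so it holds on the whole image of $\Phi$. The forms in $m$ variables with $\brk_S\leq k$ make up a variety of dimension at most $km$. By Proposition \ref{prop:count},
\[
k\geq n+\frac{|\Lambda|-(n_0^d+1)\,n}{m}=n+\Theta(n).\qedhere
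\]
\end{proof}

In terms of border apolarity, the obstruction appears only in the top degree. Recall from \cite{BB21} that $\mathrm{Slip}_{n,\PP^{n-1}}$ is the closure, in the multigraded Hilbert scheme, of the set of ideals of $n$ independent points of $\PP^{n-1}$. It is a projective variety. We write $\Ann(F)$ for the apolar ideal of the form $F$.

\begin{corollary}
Let $F$ be as in Theorem \ref{thm:main}. Some ideal $\mathfrak a\in\mathrm{Slip}_{n,\PP^{n-1}}$ satisfies $\mathfrak a_{d-1}=\Ann(F)_{d-1}$, but no ideal in $\mathrm{Slip}_{n,\PP^{n-1}}$ is contained in $\Ann(F)$.
\end{corollary}
\begin{proof}
Since $\brk_{(1,d-1)}(F)=n$, the tensor $F$ is a limit of sums $\sum_{i=1}^n\ell'_i\otimes\ell_i^{\otimes(d-1)}$, and we may take the $\ell_i$ independent. Along a subsequence, the ideals of the point sets $\{[\ell_1],\ldots,[\ell_n]\}$ converge to some $\mathfrak a$. Then $\mathfrak a_{d-1}$ annihilates $\partial F$, so $\mathfrak a_{d-1}\subseteq\Ann(F)_{d-1}$, and both spaces have codimension $n$. An ideal in $\mathrm{Slip}_{n,\PP^{n-1}}$ contained in $\Ann(F)$ would give $\brk_S(F)\leq n$, by \cite[Theorem 3.15]{BB21}.
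\end{proof}

\begin{remark}
For these tensors $\VSPb(F,n)$ is nonempty, but none of its ideals satisfies condition (ii) or (iii) of \cite[Theorem 5.3]{MV24}. By \cite[Corollary 5.5 and Theorem 5.13]{MV24}, they are wild and not sharp.
\end{remark}

We finish by showing that the number of extra parameters in our construction has the largest possible order.

\begin{theorem}\label{thm:dim}
For fixed $d\geq3$, the set $\mathcal X_n$ of concise symmetric tensors of minimal border rank in $(\CC^n)^{\otimes d}$ has dimension $n^2+\Theta(n^{d/(d-1)})$.
\end{theorem}
\begin{proof}
For the lower bound, choose $r$ as in the proof of Theorem \ref{thm:main}, and any permitted $m_1\geq n$. For general $(\varphi,c)$, the map $\varphi$ is surjective and $F_c\in\mathcal X_n$. Such a form $\varphi^*F_c$ is determined by $\ker\varphi$ and by a concise form of minimal border rank on $\CC^m/\ker\varphi$. So the image of $\Phi$ has dimension at most $n(m-n)+\dim\mathcal X_n$. Proposition \ref{prop:count} gives $\dim\mathcal X_n\geq n^2+|\Lambda|-O(n)$, as required.

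For the upper bound, let $F\in\mathcal X_n$. Let $C_F$ be its centroid, the space of endomorphisms $h$ with $F(hv_1,v_2,v_3,\ldots,v_d)=F(v_1,hv_2,v_3,\ldots,v_d)$ identically. The map $h\mapsto F(h\,\cdot,\cdot,\ldots,\cdot)$ is injective by conciseness. It sends $C_F$ to symmetric tensors whose derivatives lie in $\partial F$. The space of these tensors is dual to the degree $d$ part of the quotient of the polynomial ring by the ideal generated by $\Ann(F)_{d-1}$. This quotient has dimension $n$ in degree $d-1$. Let $k$ be least with $n\leq\binom{k+d-2}{d-1}$. Macaulay's bound on the growth of Hilbert functions \cite[Theorem 4.2.10]{BH98} gives
\[
\dim C_F\leq\binom{k+d-1}{d}=O(n^{d/(d-1)}).
\]

Now consider the map
\[
\mathcal X_n\times\GL_n^{d-1}\longrightarrow(\CC^n)^{\otimes d},\qquad(F,g_2,\ldots,g_d)\longmapsto F(\cdot,g_2\,\cdot,\ldots,g_d\,\cdot).
\]
Its image consists of tensors of border rank $n$, so it has dimension at most $dn^2$. Suppose that $(F,g)$ and $(F',g')$ have the same image. Then $F'=F(\cdot,h_2\,\cdot,\ldots,h_d\,\cdot)$ with $h_j=g_j(g'_j)^{-1}$, and the symmetry of $F'$ in the factors $1$ and $j$ shows that $h_j\in C_F$. Hence every fibre has dimension $O(n^{d/(d-1)})$. Therefore $\dim\mathcal X_n+(d-1)n^2\leq dn^2+O(n^{d/(d-1)})$.
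\end{proof}

\end{document}
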